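\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lmm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{CEx}[Th]{Counter-example}
\newtheorem{Qu}[Th]{Question}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Is}{\operatorname{Isom}}

\title{Recognizing buildings and symmetric spaces\\ from the shape of large balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kleiner and Leeb showed that the asymptotic cones of symmetric spaces and of Bruhat--Tits buildings are Euclidean buildings. We prove a converse. If the asymptotic cones of a graph of bounded degree are uniformly biLipschitz to thick Euclidean buildings of a given irreducible type and of dimension at least three, then the graph is quasi-isometric to a symmetric space or to a Bruhat--Tits building. The same holds in dimension two if the cones are Moufang. In particular, a finitely generated group with such cones is a uniform lattice, up to a finite kernel. We deduce a local-to-global theorem for vertex-transitive graphs whose balls only resemble those of a building or of a symmetric space.
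\end{abstract}

\section{Introduction}

Several classical theorems share one pattern: a space whose balls have the right shape turns out to come from an algebraic group. Cartan's theorem on manifolds with parallel curvature is of this kind. So is Tits' recognition of Bruhat--Tits buildings from their links \cite{Ti81,Ti86}. We study this pattern for graphs, up to quasi-isometry. Graphs are connected and carry their path metric.

The exact form of the problem is due to Benjamini and Georgakopoulos.

\begin{Def}
A graph $Y'$ is \textbf{$R$-locally} a vertex-transitive graph $Y$ if each of its pointed balls of radius $R$ is isomorphic to that of $Y$. The graph $Y$ is \textbf{LG-rigid} if, for some $R$, it covers all the graphs which are $R$-locally $Y$.
\end{Def}

\begin{Ex}
Let $n\geq4$ and let $\mathbb K$ be a non-Archimedean local field of characteristic zero. De la Salle and Tessera \cite{ST2} proved that the building of $PSL_n(\mathbb K)$ is LG-rigid. Escalier \cite{Esc} extended this to a class of graphs quasi-isometric to the building, which contains the Cayley graphs of torsion-free lattices.
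\end{Ex}

\begin{CEx}\label{cex}
Some Cayley graph of $SL_4(\mathbb Z)$ is not LG-rigid, although another one is \cite{ST1}. The building of $PSL_n(\mathbb F_p((t)))$ is not LG-rigid for $n\geq 3$, since it shares arbitrarily large balls with buildings over other fields \cite{ST2}.
\end{CEx}

Thus LG-rigidity is not a quasi-isometry invariant. It also requires that a model be given in advance and that its balls be matched exactly. This leads to the following question.

\begin{Qu}
Can buildings, symmetric spaces and their lattices be recognized from the \emph{approximate} shape of their balls?
\end{Qu}

Throughout the paper, $W$ is a finite irreducible reflection group of rank $r\geq2$. A \textbf{model space} is the symmetric space or the Bruhat--Tits building of a simple algebraic group over a local field, with relative Weyl group $W$.

The approximate shape of the large balls of a graph $Y$ is recorded by its \emph{asymptotic cones}. These are the ultralimits of the pointed spaces $(Y,y_m,d/\mu_m)$, where the $y_m$ are any vertices and $\mu_m\to\infty$. Euclidean buildings are understood in the sense of \cite{KL}, so they need not be simplicial. We call one \emph{thick everywhere} if, in each apartment, each hyperplane parallel to a wall bounds at least three half-apartments.

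\begin{Def}
An \textbf{$L$-building} is a metric space which is $L$-biLipschitz equivalent to a Euclidean building that has spherical Weyl group $W$ and is thick everywhere. It is \textbf{Moufang} if its spherical building at infinity is. This is automatic when $r\geq3$ \cite{Ti74}.
\end{Def}

\begin{Ex}[Kleiner, Leeb \cite{KL}]\label{exKL}
If $Y$ is quasi-isometric to a model space, there is $L$ such that all its asymptotic cones are $L$-buildings.
\end{Ex}

Our first result is a converse for groups.

\begin{Th}\label{thG}
Let $\Gamma$ be a finitely generated group. Suppose that, for some $L$, all the asymptotic cones of a Cayley graph of $\Gamma$ are Moufang $L$-buildings. Then $\Gamma$ maps with finite kernel onto a uniform lattice in the isometry group of a model space.
\end{Th}

It follows from our main theorem, in which no symmetry is assumed.

\begin{Th}\label{thMain}
Let $Y$ be a graph of bounded degree. Suppose that, for some $L$, all the asymptotic cones of $Y$ are Moufang $L$-buildings. Then $Y$ is quasi-isometric to a model space.
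\end{Th}

For $r\geq 3$ this is a characterization, by Example~\ref{exKL}. One may read it as a large-scale form of Tits' classification of affine buildings, in which real and complex groups appear alongside the non-Archimedean ones.

The proof tolerates a fixed relative error, so the theorem has a version with finite balls. We give symmetric spaces the Killing metric, and we scale Bruhat--Tits buildings so that chambers have diameter one.

\begin{Def}
A graph $Y$ is \textbf{$(L,\varepsilon)$-modelled at scale $R$} if, for each vertex $y$, there are a model space $X$ of dimension at most $L$ and a map $f\colon B_Y(y,R)\to X$ such that
\[
L^{-1}d(a,b)-\varepsilon R\leq d(f(a),f(b))\leq L\,d(a,b)+\varepsilon R,
\]
and such that $B_X(f(y),R/L)$ lies in the $\varepsilon R$-neighbourhood of the image of $f$.
\end{Def}

The space $X$, and hence the field, may change from one ball to another.

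\begin{Th}\label{thBalls}
Let $r\geq3$. For each $L$ there is $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item A graph of bounded degree which is $(L,\varepsilon)$-modelled at all large scales is quasi-isometric to a model space.
\item For all $D$ and $R_0$ there is $R_1$ such that every vertex-transitive graph of degree at most $D$ which is $(L,\varepsilon)$-modelled at all scales in $[R_0,R_1]$ is covered by a graph quasi-isometric to a model space.
\end{enumerate}
\end{Th}

The hypothesis of the second statement concerns a single finite ball, and the graph itself may be finite. The statement holds for all types and all characteristics. In exchange, its conclusion does not name the model space, as one should expect from Counter-example~\ref{cex}.

We now comment on the assumptions of Theorem~\ref{thMain}. In rank one, the geodesic spaces whose cones are all trees are the hyperbolic spaces \cite{Gro}, and most of them are not algebraic. Products of hyperbolic groups show that irreducibility cannot simply be dropped. The Moufang condition is needed when $r=2$: an exotic $\tilde A_2$-building has buildings as cones, but it is not quasi-isometric to a model space \cite{KW}. Finally, buildings over $\mathbb Q((t))$ show that some restriction on the degree is needed.

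The closest earlier results assume more. The quasi-isometric rigidity theorem of Kleiner and Leeb \cite{KL}, and its sublinear extension by Grayevsky \cite{Gra}, start from a globally defined map to a known model. Leeb \cite{Lee} needs no such map, but he starts from a CAT(0) space whose Tits boundary is already known to be a building. Here we have no global map, no curvature bound and no boundary.

\paragraph{Sketch of the proof.}
The building structure of a cone is determined by its metric. By an argument borrowed from Beth's definability theorem, it can then be read approximately in the graph itself. This lets us define regular rays in $Y$. The relative position of two rays, an element of $W$, can only increase with the scale, so it stabilizes. The rays therefore form a compact spherical building $\Delta$. As in the work of Burns and Spatzier \cite{BS}, a classification theorem identifies $\Delta$ with the boundary of a model space $X$.

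It remains to compare $Y$ with $X$. Certain finite configurations of $\Delta$, called pinnings, have a centre in $X$ and a coarse centre in $Y$, just as ideal triangles do in a hyperbolic space. We show that matching the two centres gives a quasi-isometry. The key step is a geometric version of the remark that $|x|\leq1$ in a valued field if and only if the powers of $x$ are bounded.

\paragraph{Organization of the paper.}
Section~\ref{sFrame} gathers the material on buildings and proves the definability statement. Section~\ref{sBoundary} constructs $\Delta$, and Section~\ref{sQI} constructs the quasi-isometry. The three theorems above are deduced in Section~\ref{sAppl}.

\section{Framework}\label{sFrame}

The group $W$ acts on a Euclidean space $V$ of dimension $r$. We fix a closed chamber $V^+$, with simple reflections $s\in S$ and simple roots $\alpha_s$ of norm one. We write $\leq$ for the Bruhat order and $w_0$ for the longest element. A \emph{symmetry} is a linear isometry of $V$ which preserves $V^+$.

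\subsection{Spherical buildings}

Spherical buildings are thick and of type $(W,S)$. We view them as sets of chambers with a Weyl distance $\delta$, see \cite[Chapter~5]{AB}. A \emph{morphism} is a map $\pi$ such that $\delta(\pi\xi,\pi\eta)\leq\delta(\xi,\eta)$ for all $\xi,\eta$. If $\pi\xi$ and $\pi\eta$ are opposite, then so are $\xi$ and $\eta$, and $\pi$ is an isomorphism between the apartments that these pairs span.

The \emph{projection} between two opposite panels is the bijection which sends a chamber of the first to the only chamber of the second that is not opposite to it. A morphism commutes with this projection whenever the images of the two panels are opposite.

\begin{Def}
A \textbf{pinning} $P=(\xi,\eta,(\zeta_s)_{s\in S})$ consists of two opposite chambers $\xi,\eta$ and of chambers $\zeta_s$ opposite to $\eta$ with $\delta(\xi,\zeta_s)=s$. We say that $P$ \textbf{lies on} $(\xi,\eta)$. It \textbf{survives} under a morphism if its image is a pinning.
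\end{Def}

Given $P$, let $\Pi_s$ be the $s$-panel of $\xi$ and let $\bar\Pi_s$ be the panel of $\eta$ opposite to $\Pi_s$. Put $\xi_s=\proj_{\Pi_s}\eta$ and $\bar\zeta_s=\proj_{\bar\Pi_s}\zeta_s$. We define two new configurations.
\begin{itemize}
\item $\bar P$ consists of the pair $(\eta,\xi)$ and the chambers $\bar\zeta_s$.
\item $P^s$ is obtained from $P$ by replacing $\eta$ with $\bar\zeta_s$ and $\zeta_s$ with $\xi_s$.
\end{itemize}

\begin{Lmm}\label{moves}
Both $\bar P$ and $P^s$ are pinnings, and they survive whenever $P$ does.
\end{Lmm}

\begin{proof}
The chamber $\bar\zeta_s$ differs from $\eta$ and is opposite to $\xi$ and to $\xi_s$. For $t\neq s$ we have $\delta(\xi_t,\bar\zeta_s)\in\{tw_0,tsw_0\}$. So $\xi_t$ is the chamber of $\Pi_t$ not opposite to $\bar\zeta_s$, and $\zeta_t$ is opposite to $\bar\zeta_s$. This proves the first claim. Both constructions commute with any morphism under which $P$ survives, which proves the second.
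\end{proof}

\subsection{Euclidean buildings}\label{ssEucl}

Let $\cX$ be a Euclidean building which is thick everywhere. Once a \emph{labelling} of the types is chosen, it has a vector distance $\vec d\colon\cX\times\cX\to V^+$. Changing the labelling composes $\vec d$ with a symmetry. We write $\partial\cX$ for the building at infinity and $\Sigma_x$ for the link at $x$. The following facts are standard \cite{KL,Par}.
\begin{itemize}
\item[(E1)] Taking germs is a surjective morphism $\partial\cX\to\Sigma_x$. Two rays from $x$ have initial segments in a common apartment. Any two rays are asymptotic to rays in a common apartment.
\item[(E2)] Two rays from $x$ whose angle at $x$ equals their Tits angle lie in a common apartment.
\item[(E3)] Two opposite chambers of $\partial\cX$ are opposite in $\Sigma_x$ if and only if $x$ lies in the apartment that they span.
\item[(E4)] The chambers of a panel of $\partial\cX$ are the ends of a real tree, the \emph{panel tree}, which branches at every point. There is a natural map of $\cX$ onto this tree. Two chambers of the panel agree in $\Sigma_x$ if and only if they define the same direction at the image of $x$.
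\end{itemize}

Let $\cA$ be an apartment of $\partial\cX$, bounding the apartment $F$ of $\cX$. A \emph{branch} of $\cA$ is a chamber $\zeta\notin\cA$ which has a panel in $\cA$. By (E3) and (E4), the points $x$ such that $\cA\cup\{\zeta\}$ injects into $\Sigma_x$ form a hyperplane $H(\zeta)$ of $F$. Its boundary is the wall of $\cA$ through that panel. Hence a pinning of $\partial\cX$ survives in $\Sigma_x$ for exactly one point $x$, the intersection of the $H(\zeta_s)$. We call this point its \emph{centre}.

Fix a chamber $\xi$ in a panel, and a Busemann function on the panel tree which increases towards $\xi$. For chambers $a\neq\xi$ and $b$ of the panel, the \emph{height} $h(a,b)$ is the value of this function at the centre of the tripod $(\xi,a,b)$. We put $h(a,a)=-\infty$ and $h(a,\xi)=+\infty$. On chambers other than $\xi$, the height is symmetric and satisfies
\begin{equation}\label{ultra}
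h(a,b')\leq\max\big(h(a,b),h(b,b')\big).
\end{equation}
For a pinning and a branch $b\in\Pi_s$, the height $h(\xi_s,b)$ is the value of $\alpha_s$ on $H(b)$, up to an additive constant.

\begin{Th}[Kleiner, Leeb {\cite[Theorems 5.1.1, 5.2.1 and 1.2.3]{KL}}]\label{thKL}\leavevmode
\begin{enumerate}
\item An ultralimit of Euclidean buildings with spherical Weyl group $W$ is again one. So is an asymptotic cone of a symmetric space with Weyl group $W$, and such a cone is thick everywhere.
\item A homeomorphism between irreducible Euclidean buildings of dimension at least two which are thick everywhere is a homothety.
\end{enumerate}
\end{Th}

The apartments and the vector distance of an ultralimit of buildings are the limits of those of the terms. So the limit is thick everywhere if the terms are. This also holds if the terms are thick simplicial buildings whose chambers have diameter tending to zero. The proof in \cite{KL} of the statement on ultralimits applies to any countably incomplete ultrafilter.

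By the second statement, the CAT(0) building metric of an $L$-building $(\cX,d)$ is unique up to a factor. We always choose it $L$-biLipschitz to $d$. Segments, angles and apartments refer to this CAT(0) metric.

\subsection{Model spaces}\label{ssModel}

A spherical building is \emph{compact} if its sets of vertices of each type carry compact Hausdorff topologies, and the chambers form a closed subset of the product of these sets. The next theorem combines the connected case, which goes back to Burns and Spatzier, with the totally disconnected case.

\begin{Th}[Burns, Spatzier \cite{BS}; Grundh\"ofer, Kramer, Van Maldeghem, Weiss \cite{GKVW}]\label{thClass}
An infinite irreducible compact Moufang building of rank at least two is isomorphic, as a topological building, to the building at infinity of the symmetric space or Bruhat--Tits building of a simple algebraic group over a local field.
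\end{Th}

Let $X$ be a model space. We recall some structure theory, see \cite{AB,Wei,Hel}. The root groups of $\partial X$ generate a closed subgroup $G$ of $\Is(X)$, which acts properly and cocompactly on $X$. It is transitive on pairs of opposite chambers, and the stabilizer of such a pair is cocompact on the corresponding flat $F$.

Let $\cA=\partial F$ and let $\zeta$ be a branch of $\cA$. Its wall cuts $\cA$ into two halves $\cA^+$ and $\cA^-$, and bounds a third half-apartment $\cA'$ which contains $\zeta$. Let $U^\pm$ be the root group of $\cA^\pm$. It fixes every chamber that has a panel in the interior of $\cA^\pm$. Let $u\in U^+$ send $\cA^-$ to $\cA'$. There is a unique element
\[
\mu(u)=u'uu''\qquad(u',u''\in U^-)
\]
which exchanges $\cA^+$ and $\cA^-$. It acts on $F$ as the reflection in a hyperplane $H_X(\zeta)$, which does not depend on the ordering of the two halves. For a pinning $P$ we let $c_X(P)$ be the intersection point of the hyperplanes $H_X(\zeta_s)$. These constructions are $G$-equivariant.

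Fix opposite chambers $\xi,\eta$ and an origin in their flat. The simple root group $U_s$ acts simply transitively on $\Pi_s\setminus\{\xi\}$. Let $|u|$ be the exponential of the value of $\alpha_s$ on $H_X(u\xi_s)$, with $|1|=0$. This function on $U_s$ is continuous and proper. It satisfies $|u^{-1}|=|u|$ and $|uu'|\leq C\max(|u|,|u'|)$ for some constant $C$. If $X$ is a building, the finite values of $\log|u|$ form a discrete periodic set. If $X$ is a symmetric space, $|u|$ is homogeneous under a one-parameter group of dilations of $U_s$. We put
\[
\varrho(u\xi_s,u'\xi_s)=|u^{-1}u'|.
\]
Up to a constant factor, this function on pairs in $\Pi_s\setminus\{\xi\}$ depends only on $\xi$ and $\Pi_s$. Exchanging the roles of $\xi$ and $a=\xi_s$ changes the sign of the root, so it reverses the order that $\varrho(a,\cdot)$ defines on $\Pi_s\setminus\{\xi,a\}$.

\subsection{Shapes of finite configurations}

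Let $\mathrm{Sh}_k$ be the quotient of $(V^+)^{k\times k}\setminus\{0\}$ by positive scalars and symmetries. It is compact and metrizable. The \emph{shape} of a non-constant tuple $(x_1,\dots,x_k)$ in an $L$-building is the class of $(\vec d(x_a,x_b))_{a,b}$ in $\mathrm{Sh}_k$. By Theorem~\ref{thKL} it is preserved by isometries of $L$-buildings. We fix a non-principal ultrafilter $\omega$ on $\mathbb N$.

\begin{Prop}\label{shape}
One can attach an element $\sh(\bar y)\in\mathrm{Sh}_k$ to every non-constant $k$-tuple of vertices of every graph, so that the following holds. Let $\bar y_m$ be a tuple of diameter $\mu_m$ in a graph $Y_m$. If the ultralimit of $(Y_m,d/\mu_m)$ based at $\bar y_m$ is an $L$-building, then $\lim_\omega\sh(\bar y_m)$ is the shape of the limit tuple.
\end{Prop}

\begin{proof}
We use three facts from the model theory of metric structures \cite[\S\S5 and 8]{BBHU}. We allow infinite distances, and we regard a complete metric space as a bounded structure through $d/(1+d)$. First, a $k$-tuple in such a space has a \emph{type}, and types form a compact metrizable space $\mathsf S$. Second, the type of a tuple in an ultraproduct is the limit of the types of its terms. Third, if two tuples have the same type, then for some countably incomplete ultrafilter there is an isometry between the ultrapowers of the two spaces which matches the tuples. This is the Keisler--Shelah theorem.

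Consider the tuples of diameter one in spaces where the points at finite distance from the tuple form an $L$-building. Let $\mathcal K\subset\mathsf S\times\mathrm{Sh}_k$ be the set of their pairs (type, shape). It is closed, because an ultralimit of $L$-buildings is an $L$-building and shapes pass to the limit. Shapes are preserved by ultrapowers and by isometries, so the third fact shows that the type determines the shape. Thus $\mathcal K$ is the graph of a continuous map $\Phi$ defined on a compact set $\mathsf S'\subset\mathsf S$. We may assume that $\mathsf S'$ is not empty.

For a tuple $\bar y$ of diameter $\mu$ in $Y$, choose a point of $\mathsf S'$ nearest to the type of $\bar y$ in $(Y,d/\mu)$, and let $\sh(\bar y)$ be its image under $\Phi$. The second fact and the continuity of $\Phi$ give the conclusion.
\end{proof}

The next two sections work under the following assumptions.

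\begin{center}
\fbox{\parbox{0.92\textwidth}{\textbf{Hypothesis (H)}
\begin{enumerate}
\item For each $m$, $Y_m$ is a graph of degree at most $D_m<\infty$.
\item There is a sequence $\lambda^{(m)}\to\infty$ such that, for all $y_m\in Y_m$ and all $\mu_m\geq\lambda^{(m)}$, the ultralimit of $(Y_m,y_m,d/\mu_m)$ is a Moufang $L$-building.
\end{enumerate}}}
\end{center}

\begin{Th}\label{thH}
Under (H), the graph $Y_m$ is quasi-isometric to a model space for $\omega$-almost all $m$.
\end{Th}

From now on $Y$, $D$ and $\lambda$ denote the ultraproducts of the $Y_m$, $D_m$ and $\lambda^{(m)}$. Sets and maps which are ultraproducts are called \emph{internal}. We use \L o\'s's theorem freely, so induction, choice and compactness arguments are available for internal objects. Recall that an internal set of infinitesimals is bounded by an infinitesimal. Recall also the \emph{overspill} principle: an internal set which contains all large standard integers contains arbitrarily small infinite ones. For $j,j'\in{}^*\mathbb N$ we write $j\ll j'$ if $j'-j$ is positive and infinite.

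\section{Following chambers across the scales}\label{sBoundary}

In this section we attach a spherical building to $Y$. Its chambers are classes of sequences of vertices, with one vertex at each scale.

\subsection{Rays}

Fix a unit vector $v$ in the interior of $V^+$ which is fixed by no non-trivial symmetry. For a standard number $Q>L^2$ and $w\in W$, let $E_w$ be the compact set of shapes of the triples $(0,v,t\,wv)$ of $V$ with $Q/L^2\leq t\leq QL^2$. For large $t$ we have $\vec d(v,t\,wv)=tv-w^{-1}v$. We can therefore fix $Q$ so that the sets $E_w$ are pairwise disjoint.

For $j\in{}^*\mathbb N$ put $\lambda_j=Q^j\lambda$. For $z\in Y$, let $\cX_{z,j}$ be the ultralimit of $(Y,z,d/\lambda_j)$, which we call a \emph{cone}, and let $\Sigma_{z,j}$ be its link at $z$. A vertex $z'$ \emph{belongs} to this cone if $d(z,z')/\lambda_j$ is finite. Changing $j$ by a standard integer only rescales the cone.

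From the function $\sh$ we read two internal functions. The first, $\angle_z(x,y)$, is the comparison angle at $z$ of the triangle $(z,x,y)$, symmetrized in $x$ and $y$. The second, $e(z,x)$, is the least angle between $\vec d(z,x)$ and an image of $v$ under a symmetry. Suppose that $d(z,x)$ and $d(z,y)$ are within a standard factor of $\lambda_j$. Then, by Proposition~\ref{shape}, the standard parts of these numbers are their true values in $\cX_{z,j}$.

Given $\tau>0$, call $x$ \emph{$j$-regular from $z$} if $|d(z,x)/\lambda_j-1|\leq\tau$ and $e(z,x)\leq\tau$.

\begin{Lmm}\label{step}
There is an infinitesimal $\tau>0$ with the following property. If $\lambda_j/2\leq d(z,x)\leq2\lambda_j$ and $|j'-j|\leq1$, there is a vertex $x'$ which is $j'$-regular from $z$ and satisfies $\angle_z(x,x')\leq e(z,x)+\tau$.
\end{Lmm}

\begin{proof}
In $\cX_{z,j}$, take a sector with tip $z$ which contains $x$. In it, take the ray nearest to $x$ whose direction is an image of $v$ under a symmetry. Let $x'$ represent a point of this ray with $d(z,x')/\lambda_{j'}=1$ in the cone. The three required inequalities then hold with an infinitesimal error. The least possible error is an internal function of $(z,x,j,j')$, so it is bounded by one infinitesimal.
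\end{proof}

\begin{Def}
A \textbf{ray} from $z$ is an internal sequence $(x_j)_{j\in{}^*\mathbb N}$ such that $x_j$ is $j$-regular from $z$ and $\angle_z(x_j,x_{j+1})\leq2\tau$ for all $j$.
\end{Def}

In $\cX_{z,j}$, the points $x_{j+k}$ with $k$ standard lie in this order on a geodesic ray from $z$, because $Q>L^2$. This geodesic has direction $v$ for exactly one labelling of the cone. Conversely, let a segment from $z$ in $\cX_{z,j}$ have direction $v$ for some labelling. Prolong it to a point at distance $\lambda_{j+k}$, and apply Lemma~\ref{step} at that scale and then recursively in both directions. This gives a ray which begins with the given segment.

Take rays $(x_j)$ from $z$ and $(y_j)$ from $z'$, and let $\lambda_j\geq d(z,z')$. Whether they define the same labelling of $\cX_{z,j}$ is an internal condition, which we read on $\sh(z,x_j,z',y_j)$. It has the same answer at $j$ and at $j+1$. By induction it does not depend on $j$, so it defines an internal equivalence relation on rays. \emph{We fix one class and discard all other rays.}

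Every vertex is the origin of a ray in this class, as one sees by starting at a large scale. So every cone is now labelled, and every chamber of $\Sigma_{z,j}$ is the germ of a ray from $z$. The rays from $z$ form a closed subset of a product of finite sets. They are therefore a compact space, in the internal sense.

\subsection{Relative position of two rays}

Let $\xi=(x_j)$ and $\eta=(y_j)$ be rays from $z$ and $z'$. Let $\pos_j(\xi,\eta)$ be an element $w$ such that $E_w$ is nearest to $\sh(z,x_j,y_{j+1})$. This is an internal function. When $z'$ belongs to $\cX_{z,j}$, the two rays define chambers of $\partial\cX_{z,j}$. Let $w_j^+$ be their Weyl distance, and let $w^-_j\leq w_j^+$ be that of their images in $\Sigma_{z,j}$.

Call $j$ \emph{stable} if $z=z'$ in $\cX_{z,j}$ and $w_j^-=w_j^+$. By (E1) and (E2):
\begin{itemize}
\item[(a)] $\pos_{j+k}=w_j^+$ for all large standard $k$;
\item[(b)] if $j$ is infinite and $z=z'$ in $\cX_{z,j}$, then $\pos_{j-k}=w_j^-$ for all large standard $k$;
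\item[(c)] if $j$ is stable, then $\pos_j=w^+_j$.
\end{itemize}
Let $\Theta$ be the finite set of angles between $v$ and the vectors $wv$.

\begin{Lmm}\label{mono}
Suppose that $z'$ belongs to $\cX_{z,j}$.
\begin{enumerate}
\item Let $\theta\in(0,\pi)\setminus\Theta$ be standard, and let $z=z'$ in $\cX_{z,i}$. If $\angle_z(x_i,y_i)\geq\theta$, then the same holds at all larger scales.
\item If $j\ll j'$, then $w_j^+\leq w_{j'}^-$.
\item All large enough scales $i$ are stable, with the same value of $\pos_i$.
\end{enumerate}
\end{Lmm}

\begin{proof}
(1) In the CAT(0) space $\cX_{z,i}$, the comparison angle at scale $i+1$ is at least the one at scale $i$. Suppose that both are equal to $\theta$. Then the triangle $(z,x_{i+1},y_{i+1})$ is flat \cite[II.2.10]{BH}, so $\theta$ is the angle of the two rays at $z$. That angle lies in $\Theta$, a contradiction. Hence the standard part of $\angle_z(x_{i+1},y_{i+1})$ is larger than $\theta$. We conclude by induction.

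(2) and (3). For $i\gg j$ the origins agree in $\cX_{z,i}$. Choose one standard $\theta$ in each gap of $\Theta$. If $i$ is not stable, then by (E2) the angle at $z$ is smaller than the Tits angle. So the comparison angle crosses one of the chosen values at a scale finitely far from $i$. By (1), each value is crossed at most once. The unstable scales $i\gg j$ thus form finitely many classes modulo the standard integers.

On an internal interval of stable scales, $\pos$ takes the same value at consecutive scales by (c), so it is constant. This gives (3). For (2), we insert the unstable classes between $j$ and $j'$ and use $w_i^-\leq w_i^+$. This reduces us to the case where every $i$ with $j\ll i\ll j'$ is stable. By (a), (b) and overspill, there are $j\ll i<i'\ll j'$ with $\pos_i=w_j^+$ and $\pos_{i'}=w^-_{j'}$. These two values are equal.
\end{proof}

Let $\delta(\xi,\eta)$ be the eventual value of $\pos_i(\xi,\eta)$. This is an internal function, and
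\begin{equation}\label{chain}
w_j^-\leq w_j^+\leq w_{j'}^-\leq w^+_{j'}\leq\delta(\xi,\eta)\qquad\text{for }j\ll j'.
\end{equation}
For finitely many rays, $\delta$ is their Weyl distance in $\partial\cX_{z,j}$ as soon as $j$ is large. Hence $\delta=1$ is an equivalence relation and $\delta$ passes to the quotient. We call this quotient $\Delta$.

\subsection{The building at infinity}

\begin{Lmm}\label{proj}\leavevmode
\begin{enumerate}
\item Every element of $\Delta$ is represented by a ray from any given vertex $z$.
\item If $\delta(\xi,\eta)=w$ and $sw<w$, there is $\zeta\in\Delta$ with $\delta(\zeta,\xi)=s$ and $\delta(\zeta,\eta)=sw$.
\end{enumerate}
\end{Lmm}

\begin{proof}
(1) Let $\xi$ be a ray, and choose $j_1$ such that its origin equals $z$ in $\cX_{z,j_1}$. Given $J\geq j_1$, choose $J'\gg J$ and a ray $\zeta$ from $z$ with the same germ as $\xi$ in $\Sigma_{z,J'}$. By \eqref{chain} and (c), we have $\pos_i(\zeta,\xi)=1$ for $j_1\leq i\leq J$. This is an internal closed condition on $\zeta$. By compactness, one ray $\zeta$ satisfies it for all $J$.

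(2) Represent $\xi$ and $\eta$ by rays from $z$ for which all scales $i\geq j_1$ are stable, with position $w$. Given $J\geq j_1$, choose $J'\gg J$ and a ray $\zeta$ from $z$ whose germ in $\Sigma_{z,J'}$ is at distance $s$ from $\xi$ and $sw$ from $\eta$. Let $j_1\leq i\leq J$. In $\Sigma_{z,i}$ and in $\partial\cX_{z,i}$, these two distances are at most $s$ and $sw$, while $\xi$ and $\eta$ are still at distance $w$. Comparing lengths shows that they equal $s$ and $sw$. So $\pos_i(\zeta,\xi)=s$ and $\pos_i(\zeta,\eta)=sw$. We conclude by compactness as before.
\end{proof}

By the first statement and \eqref{chain}, there are well-defined maps
\[
\Delta\longrightarrow\partial\cX_{z,j}\longrightarrow\Sigma_{z,j}
\]
which do not increase $\delta$. The first depends only on the cone, not on its base point, and the composition is onto.

\begin{Lmm}\label{lift}
Let $\xi\in\Delta$. Every chamber $b$ of $\Sigma_{z,j}$ at distance $s$ from the image of $\xi$ is the image of some $\zeta\in\Delta$ with $\delta(\zeta,\xi)=s$.
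\end{Lmm}

\begin{proof}
Choose $\eta\in\Delta$ whose image is opposite to that of $\xi$ but not to $b$. Then $\delta(\xi,\eta)=w_0$. Let $\zeta$ be given by Lemma~\ref{proj}. Its image lies in the $s$-panel of $b$ and is not opposite to the image of $\eta$. So it is $b$.
\end{proof}

The internal set $\Delta$ is the ultraproduct of sets $\Delta_m$.

\begin{Prop}\label{bdry}
For almost all $m$, $\Delta_m$ is an infinite compact Moufang building of type $(W,S)$.
\end{Prop}

\begin{proof}
\emph{Building axioms.} We check (WD1)--(WD3) of \cite[Definition~5.1]{AB} for $\Delta$. The first two involve at most three chambers, so they can be read in $\partial\cX_{z,j}$ for large $j$. The third asks, when $\delta(\xi,\eta)=w$, for a chamber at distance $s$ from $\xi$ and $sw$ from $\eta$. If $sw<w$, this is Lemma~\ref{proj}. Otherwise any chamber at distance $s$ from $\xi$ will do, by (WD2). Lemma~\ref{lift} provides at least two of them. So $\Delta$ is a thick building.

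\emph{Topology.} Fix $z$ and give $\Delta$ the quotient topology of the space of rays from $z$. For two such rays $\xi,\eta$, take $j$ with $w_j^-=\delta(\xi,\eta)$. If $\xi',\eta'$ have the same $j$-th terms as $\xi,\eta$, then $\delta(\xi',\eta')\geq\delta(\xi,\eta)$ by \eqref{chain}. So, for each $I\subset S$, the equivalence relation $\delta\in\langle I\rangle$ is closed, and its quotient is compact and Hausdorff. These quotients include $\Delta$ and its sets of vertices of each type. The map from $\Delta$ to the product of the vertex sets is continuous and injective, hence a closed embedding.

\emph{Infiniteness.} In $\cX_{z,j}$ there are two segments from $z$ of direction $v$ which begin together and then separate. Extending them to rays shows that $\Delta\to\Sigma_{z,j}$ is never injective. If almost all $\Delta_m$ were finite, there would be a scale beyond which $\pos=\delta$ on an internal set of representatives. The map would then be injective for large $j$.

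\emph{Moufang property.} It is automatic if $r\geq3$. Let $r=2$. Every finite subset of $\Delta$ embeds in some Moufang polygon $\partial\cX_{z,j}$. So $\Delta$ embeds in an ultraproduct of Moufang polygons, which is Moufang. A thick subpolygon of a Moufang polygon is Moufang \cite[\S5.2]{VM}, so $\Delta$ is Moufang. The root elations of a Moufang polygon are definable with parameters from the incidence relation \cite[\S3]{KTV}. Those of $\Delta$ are therefore internal, and almost all $\Delta_m$ are Moufang.
\end{proof}

By Theorem~\ref{thClass} we may identify $\Delta_m$ with $\partial X_m$, for a model space $X_m$. The objects $H_X$, $c_X$ and $\varrho$ of Section~\ref{ssModel} are now internal objects attached to $\Delta$.

\section{From the boundary to the graph}\label{sQI}

We first give each pinning of $\Delta$ a centre in $Y$, and then compare it with the centre in $X$. We fix an infinite $N\in{}^*\mathbb N$ and put $\Lambda=\lambda_N$.

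\subsection{Centres in the graph}

Choose standard angles $\theta_0$ in the first gap of $\Theta$ and $\theta_1$ in the last. Call two chambers of $\Delta$ \emph{$(z,j)$-distinct} if they have representatives $(x_i),(y_i)$ from $z$ with $\angle_z(x_j,y_j)\geq\theta_0$. Define \emph{$(z,j)$-opposite} in the same way with $\theta_1$. These conditions are internal, and they persist when $j$ increases, by Lemma~\ref{mono}.

The angle between $v$ and $wv$ is least only for $w=1$ and greatest only for $w=w_0$. Hence
\begin{equation}\label{sandwich}
\text{distinct in }\Sigma_{z,j}\ \Longrightarrow\ (z,j)\text{-distinct}\ \Longrightarrow\ \text{distinct in }\partial\cX_{z,j},
\end{equation}
and the same holds for opposition.

\begin{Lmm}\label{centre}
There is an internal map $c$ from the pinnings of $\Delta$ to $Y$ with the following properties.
\begin{enumerate}
\item A pinning $P$ survives in $\partial\cX_{z,j}$ if and only if $c(P)$ belongs to $\cX_{z,j}$. In that case, if $j$ is infinite, $c(P)$ represents the centre of $P$ in this cone.
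\item Every vertex is within $\Lambda$ of some $c(P)$.
\item The vertices $c(\bar P)$ and $c(P^s)$ are within $\Lambda$ of $c(P)$.
\end{enumerate}
\end{Lmm}

\begin{proof}
Call $P$ \emph{visible} from $(z,j)$ if $\eta$ is $(z,j)$-opposite to $\xi$ and to each $\zeta_s$, and each $\zeta_s$ is $(z,j)$-distinct from $\xi$. This holds for large $j$. Choose such a pair $(z,j)$ with $j$ least, and put $c(P)=z$. By \eqref{sandwich}, $P$ survives in $\partial\cX_{z,j}$. Let $z'$ represent its centre there. If $j>0$, then $P$ survives in $\Sigma_{z',j}=\Sigma_{z',j-1}$, so it is visible from $(z',j-1)$. Hence $j=0$.

By \eqref{chain}, $P$ survives in $\partial\cX_{c(P),j}$ for all $j$, and in $\Sigma_{c(P),j}$ for all infinite $j$. Conversely, suppose that $P$ survives in $\partial\cX_{z,j}$ and that $d(z,c(P))/\lambda_j$ is infinite. Choose $i\gg j$ with $\lambda_i\leq d(z,c(P))<\lambda_{i+1}$. Then $z$ and $c(P)$ are two distinct centres of $P$ in $\cX_{z,i}$, which is impossible. This proves (1).

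By Lemma~\ref{lift}, a pinning of $\Sigma_{z,0}$ lifts to a pinning of $\Delta$, so (2) follows from (1). Statement (3) follows from (1) and Lemma~\ref{moves}, applied to $\partial\cX_{c(P),0}$.
\end{proof}

\subsection{Reflecting walls}

To compare heights in $X$ with heights in the cones, we need an operation which has the same effect in both. We define it by projections alone.

Let $\zeta,\zeta'$ be branches of an apartment $\cA$ of $\Delta$ which lie on different walls. The wall of $\zeta$ bounds three half-apartments $\cA^+,\cA^-,\cA'$ as in Section~\ref{ssModel}. We name them so that the panel $p$ of $\zeta'$ in $\cA$ is interior to $\cA^+$. Let $p'$ be the panel opposite to $p$ in $\cA^+\cup\cA'$. Let $p''$ be the panel opposite to $p'$ in $\cA'\cup\cA^-$. Then $p''$ is the mirror image of $p$ in the wall of $\zeta$. We put
\[
\zeta*\zeta'=\proj_{p''}\proj_{p'}\zeta'.
\]
This is again a branch of $\cA$.

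\begin{Lmm}\label{refl}
The hyperplane $H_X(\zeta*\zeta')$ is the mirror image of $H_X(\zeta')$ in $H_X(\zeta)$. If $\cA\cup\{\zeta\}$ and $\cA\cup\{\zeta'\}$ inject into the boundary of a cone, then so does $\cA\cup\{\zeta*\zeta'\}$, and $H(\zeta*\zeta')$ is the mirror image of $H(\zeta')$ in $H(\zeta)$.
\end{Lmm}

\begin{proof}
Let $\mu=u'uu''$ be the element attached to $\zeta$. Let $\bar\zeta'$ be the projection of $\zeta'$ to the panel of $\cA$ opposite to $p$. Since $u$ fixes $\zeta'$, we have $\proj_{p'}\zeta'=u\bar\zeta'$. Since $u''$ fixes $\bar\zeta'$ and $u'$ fixes the chambers of $p''=\mu p$, we get
\[
\zeta*\zeta'=\proj_{p''}(u'uu''\bar\zeta')=\mu\,\proj_p\bar\zeta'=\mu\zeta'.
\]
The first claim follows by equivariance.

In the cone, let $x\in H(\zeta)\cap H(\zeta')$. In $\Sigma_x$, the three half-apartments map to three distinct half-apartments with a common wall. So $p'$ remains opposite to $p$ and to $p''$, and both projections commute with the morphism to $\Sigma_x$. Hence $\zeta*\zeta'$ is still a branch in $\Sigma_x$. Thus $H(\zeta*\zeta')$ is defined and contains $x$. Its direction is the mirror image of that of $H(\zeta')$, which proves the second claim.
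\end{proof}

The next lemma is the key step. It says that a panel is ordered in the same way by $X$ and by every cone of $Y$.

\begin{Lmm}\label{order}
Let $\xi,a,b,b'$ lie in one panel of $\Delta$, with $a,b,b'\neq\xi$. Let $\cX$ be a cone in whose boundary $a$ and $\xi$ are distinct. If $h(a,b)<h(a,b')$ in $\cX$, then there is a chamber $b''$ in the panel with
\[
\varrho(a,b)<\varrho(a,b'')<\varrho(a,b').
\]
In particular, $\varrho(a,b')\leq\varrho(a,b)$ implies $h(a,b')\leq h(a,b)$.
\end{Lmm}

\begin{proof}
Let $s$ be the type of the panel. In the panel tree, take a point of the line from $a$ to $\xi$ whose height is strictly between $h(a,b)$ and $h(a,b')$. Let $z$ be a vertex which maps to this point, and write $\cX=\cX_{z,j}$. In $\Sigma_{z,j}$ we have $b=a$, $b'=\xi$ and $a\neq\xi$.

By Lemma~\ref{lift}, lift a minimal gallery of $\Sigma_{z,j}$ which starts with $\xi,a$ and ends opposite to $\xi$. Lift also a third chamber in each panel of $\xi$. We obtain a pinning $P$ of $\Delta$ which survives in $\Sigma_{z,j}$, with $\xi_s=a$. Put $b''=\zeta_s$ and
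\[
B=\{\beta\in\Pi_s\setminus\{\xi\}:\varrho(a,\beta)\leq\varrho(a,b'')\}.
\]
We claim that $b'\notin B$. The same claim, with the roles of $\xi$ and $a$ exchanged, gives the inequality for $b$.

\emph{An operation that multiplies heights.} Choose $t\in S$ which does not commute with $s$. For a branch $\beta\in\Pi_s$, put $T(\zeta)=\beta*(\zeta_s*\zeta)$, and then
\[
\gamma=T(T(\zeta_t))\in\Pi_t,\qquad\beta^\sharp=\gamma*(\zeta_t*\zeta_s)\in\Pi_s.
\]
Take $c_X(P)$ as origin and write $H_X(\beta)=\{\alpha_s=l\}$. By Lemma~\ref{refl}, $T$ translates hyperplanes by $l\alpha_s^\vee$. So $H_X(\gamma)=\{\alpha_t=2l\,\alpha_t(\alpha_s^\vee)\}$, and
\[
H_X(\beta^\sharp)=\{\alpha_s=\kappa l\},\qquad\text{where }\kappa=2\,\alpha_t(\alpha_s^\vee)\,\alpha_s(\alpha_t^\vee)\geq2.
\]
The branches in $B$ are those with $l\leq0$, so $B\setminus\{a\}$ is stable under $\sharp$. The same formula holds in any cone where $P$ survives and $\beta$ is still a branch, with the centre of $P$ as origin.

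\emph{Choice of a scale.} The internal set $B$ is compact and does not contain $\xi$. Fix a ray from $z$ representing $\xi$. Each ray from $z$ representing an element of $B$ makes an angle at least $\theta_0$ with it at some scale. This condition is open and persists at larger scales. By compactness there is a least $i\geq j$ such that every chamber of $B$ is $(z,i)$-distinct from $\xi$.

In $\cX_{z,i}$ the centre of $P$ is $z$, and we measure heights from $z$. If $h(a,\beta)>L$, the rays of direction $v$ from $z$ to $\beta$ and to $\xi$ agree up to length $L$, so $\beta$ is not $(z,i)$-distinct from $\xi$. Hence $h(a,\beta)\leq L$ for all $\beta\in B$.

Suppose now that $b'\in B$. Then some $\beta\in B$ agrees with $\xi$ in $\Sigma_{z,i}$. Indeed, if $i=j$ we take $\beta=b'$. If $i>j$, we take a chamber of $B$ which is not $(z,i-1)$-distinct from $\xi$, and apply \eqref{sandwich}. This chamber satisfies $0<h(a,\beta)\leq L$. Applying $\sharp$ a standard number of times gives a chamber of $B$ of height larger than $L$, a contradiction.
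\end{proof}

\subsection{Quasi-isometry with the model space}

\begin{Prop}\label{flat}
For every $t\in{}^*\mathbb N$ there is $t'\in{}^*\mathbb N$ such that, for any two pinnings $P,P'$ lying on the same pair of chambers,
\begin{enumerate}
\item $d(c_X(P),c_X(P'))\leq t$ implies $d(c(P),c(P'))\leq t'$;
\item $d(c(P),c(P'))\leq t$ implies $d(c_X(P),c_X(P'))\leq t'$.
\end{enumerate}
\end{Prop}

\begin{proof}
The numbers $\log\varrho(\xi_s,\zeta_s)$ are linear coordinates of $c_X(P)$ in the flat.

(1) Define a \emph{step} to be the replacement of one chamber $\zeta_s=b$ by a chamber $b'$, subject to the following condition, where $a=\xi_s$. If $X$ is a building, no value of $\varrho(a,\cdot)$ lies strictly between $\varrho(a,b)$ and $\varrho(a,b')$. If $X$ is a symmetric space, the ratio of these two numbers lies in $[\nu^{-1},\nu]$. Here $\nu>1$ is chosen so that $|u^{-1}u'|\leq|u|$ whenever $u'$ is a dilate of $u$ with $|u|\leq|u'|\leq\nu|u|$. Such a $\nu$ exists because $\{|u|=1\}$ is compact.

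One passes from $P$ to $P'$ in a number of steps bounded in terms of $t$ and $X$. So it is enough to show that one step moves $c$ by at most $\Lambda$. Suppose not, and take the cone at the scale of the displacement. This scale is infinite. By Lemma~\ref{centre}, the two pinnings survive in this cone and have distinct centres. They differ only in $\zeta_s$, so we may assume that $h(a,b)<h(a,b')$, both heights being finite.

If $X$ is a building, this contradicts Lemma~\ref{order}. If $X$ is a symmetric space, that lemma gives $\varrho(a,b)<\varrho(a,b')$. Let $b_0$ be the dilate of $b'$ about $a$ with $\varrho(a,b_0)=\varrho(a,b)$. Then $\varrho(b_0,b')\leq\varrho(b_0,a)$ by the choice of $\nu$. Lemma~\ref{order} gives first $h(a,b_0)\leq h(a,b)$, and then $h(b_0,b')\leq h(b_0,a)$. By \eqref{ultra} we get $h(a,b')\leq h(a,b)$, a contradiction.

(2) Put $z=c(P)$ and choose $j$ with $\lambda_j\geq t$. Both pinnings survive in $\partial\cX_{z,j}$. Fix $s$, put $a=\xi_s$, and let $b,b'$ be the $s$-th chambers of the two pinnings, with $\varrho(a,b)\leq\varrho(a,b')$. The heights $h(a,b)$ and $h(a,b')$ are finite.

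Choose $K>C$, depending only on $X$, such that every interval $[x,Kx]$ with $x>0$ contains a value of $\varrho(a,\cdot)$. Suppose that $\varrho(a,b')\geq K^{2n}\varrho(a,b)$. Then there are chambers $b_1,\dots,b_n$ in the panel with
\[
\varrho(a,b)\leq\varrho(a,b_k)\leq\varrho(a,b')\quad\text{and}\quad\varrho(a,b_{k+1})\geq K\varrho(a,b_k).
\]
For $k<l$ we have $\varrho(b_k,b_l)\geq\varrho(b_k,a)$, since $K>C$. By Lemma~\ref{order}, each $h(a,b_k)$ is finite and $h(b_k,b_l)\geq h(b_k,a)>-\infty$. So the $b_k$ are pairwise distinct in $\partial\cX_{z,j}$, and hence in $\Sigma_{z,j+N}$.

Represent the $b_k$ by an internal family of rays from $z$. Their terms of index $j+N$ are distinct vertices of the ball $B_Y(z,2\lambda_{j+N})$. Thus $n\leq D^{2\lambda_{j+N}+1}$. This bounds each coordinate of $c_X(P)-c_X(P')$ independently of $P$ and $P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thH}]
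Statements (2) and (3) of Lemma~\ref{centre} and Proposition~\ref{flat} are internal, so they hold for almost all $m$. We fix such an $m$ and omit it. All objects are now standard.

Fix a pinning $P_0$ lying on $(\xi,\eta)$. For $k\in G$ put
\[
\ell(k)=\sup_{g\in G}d\big(c(gP_0),c(gkP_0)\big)\in[0,\infty].
\]
This function is subadditive. We show that it is bounded on compact sets.

Let $u\in U_s\setminus\{1\}$, and let $P_u$ be obtained from $P_0$ by replacing $\zeta_s$ with $u\xi_s$. Then $P_0$ and $P_u$ lie on $(\xi,\eta)$, while $(P_u)^s$ and $uP_0$ lie on $(\xi,u\eta)$. In each of these two pairs of pinnings, the centres in $X$ differ in one coordinate only, by $\log|u|-\log\varrho(\xi_s,\zeta_s)$. By Proposition~\ref{flat}(1) and Lemma~\ref{centre}(3), $\ell$ is bounded on compact subsets of $U_s\setminus\{1\}$. Replacing $P_0$ with $\bar P_0$ changes $\ell$ by at most $2\Lambda$, so the same holds for the opposite root groups $U_{-s}$.

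The groups $U_{\pm s}$ generate $G$. By Baire's theorem, each compact subset of $G$ lies in a finite power of a compact subset of $\bigcup_s U_{\pm s}\setminus\{1\}$. So $\ell$ is bounded on compact sets.

Every pinning $P$ lies on the same pair as some $gP_0$ with $c_X(gP_0)$ at bounded distance from $c_X(P)$. Then $c(gP_0)$ is at bounded distance from $c(P)$. Since $G$ acts properly on $X$, it follows that Proposition~\ref{flat}(1) holds for \emph{all} pairs of pinnings. Every point of $X$ is at bounded distance from some $c_X(P)$. So there is a map $q\colon X\to Y$ with $q(c_X(P))$ at bounded distance from $c(P)$ for all $P$. It sends points at bounded distance to points at bounded distance, and it is coarsely onto by Lemma~\ref{centre}(2).

Finally, any two points $x,x'$ of $X$ lie in a common maximal flat. So they are at bounded distance from the centres of two pinnings lying on the same pair. By Proposition~\ref{flat}(2), $d(x,x')$ is bounded in terms of $d(q(x),q(x'))$. Thus $q$ is a coarse equivalence between geodesic spaces, hence a quasi-isometry.
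\end{proof}

\section{Application to groups and to local rigidity}\label{sAppl}

\subsection{Cones and large balls}

\begin{proof}[Proof of Theorems~\ref{thMain} and \ref{thG}]
For Theorem~\ref{thMain}, apply Theorem~\ref{thH} with $Y_m=Y$ and $\lambda^{(m)}=m$. In Theorem~\ref{thG}, the group $\Gamma$ is then quasi-isometric to a model space $X$. By \cite[Theorem~1.1.3]{KL}, each quasi-isometry of $X$ is close to a unique isometry, at a distance which depends only on its constants. So the action of $\Gamma$ on itself gives a proper cocompact isometric action on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thBalls}(1)]
Suppose that the statement fails. For each $m$, take a graph $Y_m$ of bounded degree which is not quasi-isometric to a model space, and which is $(L,1/m)$-modelled at all scales beyond some $\lambda^{(m)}\geq m$.

Let $\mu_m\geq\lambda^{(m)}$ and $y_m\in Y_m$. Consider the maps $f_m$ given at the scale $R=\mu_m\sqrt m$. After dividing the metrics by $\mu_m$, they are defined on balls of radius $\sqrt m$ and have additive error $1/\sqrt m$. Their limit is an $L$-biLipschitz bijection onto an ultralimit of rescaled model spaces. There are only finitely many symmetric model spaces of dimension at most $L$. So Theorem~\ref{thKL} shows that this ultralimit is a building which is thick everywhere. It is Moufang because $r\geq3$. Thus (H) holds, and Theorem~\ref{thH} gives a contradiction.
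\end{proof}

\subsection{From one ball to a covering}

The next proposition follows the strategy of \cite{Esc}: from a graph with the right balls, we build a space which is locally isometric to the model.

\begin{Prop}\label{glue}
Let $r\geq3$, and let $Y$ be a locally finite vertex-transitive graph which is quasi-isometric to a model space $X$. For $R$ large, every graph $Y'$ which is $R$-locally $Y$ is covered by a graph quasi-isometric to a model space.
\end{Prop}

\begin{proof}
By \cite[Theorem~1.1.3]{KL}, see also \cite[\S3.B]{Cor}, the group $\Is(Y)$ acts continuously on $X$ and there is an equivariant quasi-isometry $q\colon Y\to X$. Fix a vertex $o$ and put $x_0=q(o)$. We choose constants in the following order.
\begin{itemize}
\item $t\geq1$ is such that $q(Y)$ is $t$-dense and adjacent vertices have images within $t$.
\item $l_0\geq 1$ is such that $d(x_0,q(y))\leq3t$ implies $d(o,y)\leq l_0$. Let $B$ be the open ball of centre $x_0$ and radius $T=10\,l_0t$.
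\item $l$ is such that $d(x_0,q(y))\leq2T$ implies $d(o,y)\leq l$.
\item $\rho$ is such that an isometry which fixes $B_Y(o,\rho)$ pointwise also fixes $B$ pointwise.
\end{itemize}
The last choice is possible because the pointwise stabilizer of $B$ is open. For a building, this holds since $B$ meets finitely many cells. For a symmetric space, it holds since a continuous homomorphism from a totally disconnected locally compact group to a Lie group has open kernel.

Choose pointed isomorphisms $f_y\colon B_{Y'}(y,R)\to B_Y(o,R)$. By \cite[Lemma~4.1]{ST1}, an isomorphism between large enough balls of $Y$ agrees with an element of $\Is(Y)$ on a ball of prescribed radius. So, for $R$ large and $d(y,z)\leq2l$, the map $f_yf_z^{-1}$ agrees on $B_Y(o,\rho+2l)$ with some $g_{yz}\in\Is(Y)$. If $d(y,z)\leq l$ and $d(z,w)\leq l$, then $g_{yz}g_{zw}=g_{yw}$ on $B_Y(o,\rho)$, and hence on $B$.

On $Y'\times B$, declare $(y,x)\sim(z,x')$ if $d(y,z)\leq l$ and $x=g_{yz}x'$. This is an equivalence relation. Indeed, if $d(y,w)\leq2l$ and $g_{yw}B$ meets $B$, then $d(y,w)\leq l$ by the choice of $l$. Let $M$ be the quotient, with its length metric. Each $\{y\}\times B$ embeds in $M$ as a chart, and each point of $M$ is within $t$ of the centre of some chart. So $M$ is complete and locally isometric to $X$.

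If $X$ is a symmetric space, the universal cover $\tilde M$ is $X$. Otherwise $\tilde M$ is a locally finite thick affine building of the same type as $X$ \cite{Ti81}. It is a Bruhat--Tits building because $r\geq3$ \cite{Ti86,Wei}.

Send $y\in Y'$ to $(y,x_0)$, and send each edge to the corresponding segment in a chart. Let $\tilde Y'\to Y'$ be the pull-back of the covering $\tilde M\to M$. The image of $\tilde Y'$ in $\tilde M$ is $t$-dense, and adjacent vertices have images within $t$. Two vertices whose images are within $3t$ are joined in $\tilde Y'$ by a path of length at most $l_0$, since the corresponding path of $Y'$ stays in one chart. Hence $\tilde Y'$ is connected and quasi-isometric to $\tilde M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thBalls}(2)]
Suppose that, for each $n$, there is a counter-example $Y_n$ with $R_1=n$. The degrees are bounded, so a subsequence converges locally to a vertex-transitive graph $Y$. This graph is $(L,\varepsilon)$-modelled at all scales $R\geq R_0$. By the first statement, it is quasi-isometric to a model space. Proposition~\ref{glue} then applies to $Y_n$ for large $n$ in the subsequence, a contradiction.
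\end{proof}

\section{Conclusion and open problems}

Our construction uses all large scales, and the radius $R_1$ of Theorem~\ref{thBalls} comes from a compactness argument. In rank one a single scale is enough: a finitely presented group is hyperbolic as soon as one of its cones is a tree \cite[Appendix]{OOS}. We do not know whether this extends to higher rank.

\begin{Qu}
Let $r\geq3$. Does Theorem~\ref{thG} hold for a finitely presented group if only one of its cones is assumed to be an $L$-building?
\end{Qu}

The constant $L$ is required to be the same for all cones. This is used in Proposition~\ref{shape} and in the choice of $Q$.

\begin{Qu}
Does Theorem~\ref{thG} hold if the cones are only assumed homeomorphic to Moufang buildings?
\end{Qu}

When $r=2$ and the cones are not Moufang, the proof of Proposition~\ref{bdry} still produces a compact generalized polygon at infinity.

\begin{Qu}
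Let $r=2$. Is a finitely generated group whose cones are all $L$-buildings quasi-isometric to a symmetric space or to a locally finite, possibly exotic, affine building?
\end{Qu}

\section*{Index of notation}
\begin{description}
\item[$c(P)$, $c_X(P)$] Centres of a pinning in the graph and in the model space.
\item[$\Delta$] Building of classes of rays of $Y$.
\item[$h$, $\varrho$] Height on a panel, measured in a cone and (exponentially) in the model space.
\item[$H(\zeta)$, $H_X(\zeta)$] Hyperplane of a branch, in a cone and in the model space.
\item[$j\ll j'$] The difference $j'-j$ is positive and infinite.
\item[$\bar P$, $P^s$] Pinnings derived from $P$ (Lemma~\ref{moves}).
\item[$\pos_j$] Relative position of two rays at scale $j$.
\item[$\sh$] Approximate shape of a tuple of vertices (Proposition~\ref{shape}).
\item[$\cX_{z,j}$, $\Sigma_{z,j}$] Cone at $z$ and at scale $\lambda_j$, and its link at $z$.
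\end{description}

\end{document}
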